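\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathcal P}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{On cocompactness of the Stein--Tomas imbedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Stein--Tomas imbedding is cocompact for every real analytic hypersurface with nonvanishing Gaussian curvature, in every dimension and whatever the signs of the principal curvatures. More precisely, a function whose Fourier extension has substantial critical norm must correlate with a Knapp example, and the bounds are polynomial. As an application, the extension operator of every such surface is bounded on the critical scaling line beyond the Stein--Tomas exponent. Cocompactness persists under interpolation along that line. The proof uses neither symmetries of the surface nor bilinear restriction estimates.
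\end{abstract}
\maketitle

\section{Introduction}

An imbedding is \emph{cocompact} when a known family of rescalings accounts for all of its lack of compactness. This is the property on which the concentration compactness method rests. Cwikel and Tintarev \cite{CT} derived it by interpolation for subcritical imbeddings of fractional Sobolev and Besov spaces, using a group of isometries and a family of mollifiers. The critical imbeddings of Fourier restriction theory, such as the Strichartz imbedding mentioned in \cite{CT}, are outside the scope of that argument. For a general surface there is not even a group of rescalings. We therefore use a set of operators in its place (compare \cite{TF}).

\begin{defn}
Let $T:X\to Y$ be a bounded operator between Banach spaces, and let $\mathcal D$ be a set of bounded operators from $X$ into some Banach space. We call $T$ \emph{cocompact relative to} $\mathcal D$ if $Tu_k\to0$ in norm for every bounded sequence $u_k$ such that $g_ku_k\rightharpoonup0$ for all choices of $g_k\in\mathcal D$.
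\end{defn}

Throughout the paper, $U\subset\R^d$ is open and bounded, $\Phi:U\to\R$ is real analytic with $\det\Phi''\neq0$, and $\Sigma\subset U$ is compact and has positive measure. For $f$ supported in $\Sigma$ let
\[
Ef(t,x)=\int e^{i(x\cdot\xi+t\Phi(\xi))}f(\xi)\,d\xi,\qquad (t,x)\in\R\times\R^d .
\]
Every compact piece of a real analytic hypersurface with nonvanishing Gaussian curvature is a finite union of rotated graphs of this kind. The Stein--Tomas theorem \cite{Stein} states that $E$ maps $L^2$ into $L^{2+4/d}$. In other words, the finite mass solutions of $i\partial_tu+\Phi(D)u=0$ with spectrum in $\Sigma$ are imbedded in $L^{2+4/d}(\R^{1+d})$. The imbedding is not compact, because of Knapp's example: the characteristic function of a box on which $\Phi$ is almost affine. The basic question is whether this is the only obstruction.

When $\Phi''$ is definite, the answer is affirmative in the well studied cases; see \cite{MVV,BV} for paraboloids and \cite{FLS} for spheres. In high dimensions the proofs rely on Tao's bilinear theorem \cite{Tao}. The bilinear method also yields $L^p\to L^q$ estimates with $p>2$ on the scaling line \cite{TVV}, and the compactness theory for those estimates on the paraboloid is due to Stovall \cite{St2}.

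When $\Phi''$ is indefinite, Knapp examples can be arbitrarily eccentric, and their possible shapes depend on the higher derivatives of $\Phi$. Many estimates beyond the Stein--Tomas exponent are known off the scaling line, for instance \cite{Bo,BG,Ba}. The published results on the scaling line that we know of concern surfaces in $\R^3$. For the saddle $\xi_1\xi_2$, the refined Strichartz inequality and the profile decomposition are in \cite{RV,DMPS}, estimates with $p>2$ are in \cite{St1}, and maximizers are studied in \cite{BOS2}. The one-sheeted hyperboloid is treated in \cite{BOS1}. Very recently Craig and Stovall \cite{CS} obtained estimates on the scaling line for further hyperbolic surfaces in $\R^3$.

Our main result, Theorem \ref{main}, answers the question for all real analytic surfaces in all dimensions. Theorem \ref{beyond} deduces estimates on the scaling line with $p>2$ in the same generality. Theorem \ref{persist} shows that cocompactness holds wherever interpolation gives boundedness.

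The proof is an iteration on the \emph{shape} of wave packets. A set on which $Ef$ is critically large forces near equality in Bourgain's bush argument \cite{Bo}. Such a set is then close to a convex plate; this step is in the spirit of Christ's theory of quasiextremals \cite{Ch}. Hilbert space interpolation between the cross section of the plate and the polar of its set of frequencies produces a better shape, and the argument is repeated. The number of repetitions is unbounded, so the constants must not deteriorate. Two devices reset them after each step. An expansion property restores the lost measure, and Hoffman's error bound for linear inequalities \cite{Hof} restores the bounds on $\Phi$.

\begin{rem}
Analyticity enters only through uniform Bernstein and Remez inequalities. We do not know whether smoothness suffices. The gain in Theorem \ref{beyond} is small, and we do not claim to improve the ranges known in $\R^3$ or for definite $\Phi''$. Nor do we address the abstract question of \cite{CT} about arbitrary Banach couples.
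\end{rem}

Section 2 states the results. Sections 3--5 describe the sets on which $Ef$ can be critically large, and Section 6 deduces the theorems by interpolation. The facts we need about analytic functions and about lines are proved in Appendices A and B.

\section{Statements of the main results}

The scaling line is given by $q=q(p)=\frac{d+2}{d}\,p'$. Note that $p<q(p)$ when $p<2+2/d$.

\begin{defn}
Let $\kappa>0$. A parallelepiped $P\subset U$ is a \emph{Knapp cap} (with constant $\kappa$) if there is an affine function $\ell$ such that $|\Phi-\ell|\le\kappa|P|^{2/d}$ on $P$. We put
\[
[f]_p=\sup_P\,|P|^{-1/p'}\,\|E(f1_P)\|_\infty ,
\]
where the supremum is over all Knapp caps.
\end{defn}

Thus $[f]_p$ is the largest correlation of $f$ with a modulated and normalized Knapp example.

\begin{thm}\label{main}
There are positive constants $\kappa$, $C$ and $\beta$, depending only on $\Phi$ and $\Sigma$, such that for all $f\in L^2(\Sigma)$
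\[
C^{-1}[f]_2\le\|Ef\|_{2+4/d}\le C\,\|f\|_2^{1-\beta}\,[f]_2^{\beta}.
\]
\end{thm}

\begin{thm}\label{beyond}
There is $p_*>2$ such that $E$ maps $L^p(\Sigma)$ boundedly into $L^{q(p)}(\R^{1+d})$ for all $1\le p<p_*$.
\end{thm}

\begin{thm}\label{persist}
Suppose that $E:L^{p_1}(\Sigma)\to L^{q(p_1)}$ is bounded for some $p_1\in(2,2+2/d)$. Then for each $p\in(1,p_1)$ there are positive $\kappa$, $C$ and $\beta$ such that
\[
C^{-1}[f]_p\le\|Ef\|_{q(p)}\le C\,\|f\|_p^{1-\beta}\,[f]_p^{\beta}.
\]
\end{thm}

By Theorem \ref{beyond}, the hypothesis always holds for some $p_1$. To express the conclusion as cocompactness, let $\mathcal D_p$ consist of the operators
\[
gf=|P|^{1/p}\,\big(e^{i(x\cdot\xi+t\Phi(\xi))}f\big)\circ\alpha ,
\]
where $(t,x)\in\R^{1+d}$ and $\alpha$ is an affine bijection of $[0,1]^d$ onto a Knapp cap $P$. Since $\int gf=|P|^{-1/p'}E(f1_P)(t,x)$, we immediately obtain the following.

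\begin{cor}
For $p$ as in Theorem \ref{persist}, and in particular for $p=2$, the operator $E:L^p(\Sigma)\to L^{q(p)}$ is cocompact relative to $\mathcal D_p$.
\end{cor}

We also obtain an alternative for maximizing sequences.

\begin{cor}\label{alt}
Suppose that $\|f_k\|_2=1$ and that $\|Ef_k\|_{2+4/d}$ tends to the norm of $E$. After passing to a subsequence, either suitable modulations $e^{i(x_k\cdot\xi+t_k\Phi)}f_k$ converge in $L^2$ to a maximizer, or there are Knapp caps $P_k$ with $|P_k|\to0$ and $\inf_k\|f_k\|_{L^2(P_k)}>0$.
\end{cor}

\section{Plates and frames}

\subsection{Normalization}
Let $\B$ be the closed unit ball of $\R^d$. A function in $C_c^\infty$ is a superposition of modulations, so multiplying $f$ by it increases $[f]_p$ by at most a constant factor. It therefore suffices to prove our upper bounds for $f$ supported near one point of $\Sigma$.

Move that point to the origin, subtract an affine function from $\Phi$, and replace $\Phi$ by $r^{-2}\Phi(r\,\cdot)$ with $r$ small. These operations preserve Knapp caps, and allow us to assume the following.
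\begin{itemize}
\item The velocity map $v=-\nabla\Phi(\xi)$ has the inverse $\xi=\nabla\Psi(v)$, where $\Psi(v)=v\cdot\xi+\Phi(\xi)$. Thus $\Psi''=-(\Phi'')^{-1}$.
\item $\Phi$ and $\Psi$ are holomorphic on complex balls as large as we shall need.
\item Their Hessians are so close to constant matrices that all averages of them have determinants of modulus comparable to $1$.
\item $f$ is supported in $\nabla\Psi(\B)$.
\end{itemize}

Now let $R\ge1$. \emph{In Sections 3--5 we replace $\Phi$ and $\Psi$ by $R^2\Phi(\cdot/R)$ and $R^2\Psi(\cdot/R)$, and all constants are independent of $R$.} We write $V^*=\nabla\Psi(V)$, and $E$ acts on functions supported in $(R\B)^*$. For $z=(t,x)$, the phase of $E$ in terms of the velocity satisfies
\begin{equation}\label{phase}
\phi_z(v)=t\Psi(v)+(x-tv)\cdot\nabla\Psi(v),\qquad\nabla\phi_z(v)=\Psi''(v)(x-tv).
\end{equation}
We apply Lemma \ref{analytic}, after dilation by $R$, to the finite dimensional spaces spanned by affine functions, $\Phi$, $\Psi$, $v\cdot\nabla\Psi$ and their derivatives up to a fixed order.

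Let $\chi$ be a smooth, radially decreasing cutoff at scale $R$, with values in $[0,1]$ and equal to $1$ on $(R\B)^*$. Put $k(t,x)=\int e^{i(x\cdot\xi+t\Phi)}\chi\,d\xi$. By stationary phase and duality,
\begin{equation}\label{TT}
|k(t,x)|\lesssim|t|^{-d/2},\qquad \Big|\int Eg\,\overline G\,\Big|^2\le\|g\|_2^2\,\langle k*G,G\rangle .
\end{equation}
If $|G|\le1_\Omega$, then by Plancherel's theorem the pairs of times at distance at most $\sigma$ contribute $O(\sigma|\Omega|)$ to $\langle k*G,G\rangle$. In particular
\[
\mathcal N(\Omega):=\sup_{\|g\|_2=1}\int_\Omega|Eg|
\]
is $O(1)$ when $|\Omega|\le1$. Time slices of sets and functions are denoted by $\Omega_t$, $G_t$.

\subsection{Plates}
A \emph{plate} is a set
\[
\PP=\{(t,x):0\le t\le1,\ x-x_0-tv_0\in\Pi\},
\]
where the cross section $\Pi$ is a parallelepiped centered at $0$. The plate $\Lambda\PP$ is obtained by replacing $\Pi$ with $\Lambda\Pi$. We put $V_\Lambda(\PP)=R\B\cap(v_0+\Lambda\Pi)$. Part (a) of the next lemma is the usual local smoothing estimate \cite{KPV}.

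\begin{lem}\label{slab}
Let $\PP$ be a plate and $\Lambda\ge4$.

{\rm(a)} If $g$ vanishes on $V_\Lambda(\PP)^*$, then $\|Eg\|_{L^2(\PP)}\lesssim\Lambda^{-1/2}\|g\|_2$.

{\rm(b)} If $G$ is supported in $\PP$ and $0\le t\le1$, then the $L^2$ norm of $(k*G)_t$ outside $(\Lambda\PP)_t$ is $\lesssim\Lambda^{-1/2}\|G\|_2$.
\end{lem}

\begin{proof}
A plate is an intersection of $d$ slabs, and it suffices to prove the analogous statements for one slab. (In (a), split $g$ into $d$ pieces.) Translate, add $v_0\cdot\xi$ to $\Phi$ and change variables linearly, so that the slab is $|x_1|\le1$. By Plancherel's theorem we may fix $\xi_2,\dots,\xi_d$ and regard $\Phi$ as a function $\varphi$ of $\xi_1$.

By Lemma \ref{analytic}(ii), the support of $\chi$ splits into $O(1)$ intervals on which $\varphi'$ is monotone and of constant sign. For $g$ supported in one of them, Plancherel's theorem in $t$ gives, for every $x_1$,
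\[
\int\Big|\int e^{i(x_1\xi_1+t\varphi)}g\,d\xi_1\Big|^2dt=2\pi\int\frac{|g|^2}{|\varphi'|}\,d\xi_1 .
\]
This proves (a). Its dual handles the frequencies with $|\varphi'|\ge\Lambda/4$ in (b).

For the remaining frequencies, let $|x_1|\ge\Lambda$, $|y_1|\le1$ and $0\le s\le1$. The phase $(x_1-y_1)\xi_1+(t-s)\varphi$ has a piecewise monotone derivative of modulus at least $|x_1|/2$. So the kernel is $O(1/|x_1|)$, and its Hilbert--Schmidt norm is $O(\Lambda^{-1/2})$.
\end{proof}

\subsection{Frames}
A frame is a system of coordinates in which wave packets of unit size keep their shape for unit time. Derivatives are measured as multilinear forms.

\begin{defn}
Let $V\subset R\B$ be convex. A \emph{frame} for $V$ is a matrix $L$ with $|\det L|=1$ and $\|L\|\le R$ such that, for each $m\ge2$, the derivative of order $m$ of $\Psi\circ L$ is bounded by $C_m$ on $L^{-1}V+2\B$. Its \emph{size} is $\max(1,\operatorname{diam}L^{-1}V)$.
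\end{defn}

The constants $C_m$ are fixed once and for all by the following lemma.

\begin{lem}\label{frame}
There are an integer $D$ and constants $C_m$ such that the identity is a frame for $R\B$ and the following holds. Suppose that $A\ge2$, $|\det L|=1$, $\|L\|\le AR$, and that the derivatives of $\Psi\circ L$ of orders $2,\dots,D$ are bounded by $A$ on $L^{-1}V$. Then $V$ has a frame $L'$ with $\|L'^{-1}L\|\le A^C$.
\end{lem}

\begin{proof}
Take $D$ from Lemma \ref{analytic}(i) for the span of $\Psi$ and the affine functions. Let $C_0\ge1$ bound the derivatives of $\Psi$ of orders $2,\dots,D$ on $R\B$. By the singular value decomposition we may assume that $L=O\operatorname{diag}(e^{a_i})$ with $O$ orthogonal. Put $b_\alpha=\sup_{O^{-1}V}|\partial^\alpha(\Psi\circ O)|$, and consider the following system for $a'\in\R^d$:
\[
\sum_i a_i'=0,\qquad a_i'\le\log R,\qquad\alpha\cdot a'\le\log(C_0/b_\alpha)\quad(2\le|\alpha|\le D,\ b_\alpha\ne0).
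\]
It has the solution $a'=0$, and $a$ violates each condition by at most $\log A$.

Hoffman's theorem \cite{Hof} says that the distance from a point to the solution set of a consistent linear system is at most a constant times the largest violation, and that the constant depends only on the left hand sides. So there is a solution with $|a'-a|\le C\log A$. Put $L'=O\operatorname{diag}(e^{a_i'})$.

The derivatives of $\Psi\circ L'$ of orders $2,\dots,D$ are now $O(1)$ on $L'^{-1}V$. For each $v\in V$, apply Lemma \ref{analytic}(i) and Cauchy's estimates to $\Psi$ minus its first order Taylor polynomial at $v$. This gives bounds $C_m$ that do not depend on $A$.
\end{proof}

To work \emph{in the frame} $L$ means to apply $L^{-1}$ to $x$ and $v$, and $L^T$ to $\xi$. This preserves measures and determinants. In the frame, averages of $\Psi''$ along segments of $V+2\B$ are bounded and have determinants of modulus comparable to $1$. Hence
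\begin{equation}\label{bilip}
\nabla\Psi\text{ is bi-Lipschitz on }V+2\B\text{, with constants }O(1).
\end{equation}

\section{The inductive step}

From now on, given $\delta\in(0,1/2)$, we write $X\lessapprox Y$ for $X\le C\delta^{-C}Y$. The letter $A$ denotes numbers $\lessapprox1$ that may change from line to line.

\begin{lem}\label{step}
Let $\Omega\subset[0,1]\times\R^d$ satisfy $|\Omega|\le1$ and $|\Omega_t|\le1/\delta$ for all $t$. Let the convex set $V\subset R\B$ have a frame of size $N$. Suppose that $\int_\Omega|Eg|\ge\delta$ for some $g$ supported in $V^*$ with $\|g\|_2\le1$.

Then there is a plate $\PP$ with $|\Omega\cap\PP|\gtrapprox1$ such that, for every $\Lambda\ge1$, the set $V_\Lambda(\PP)$ has a frame of size $\lessapprox\Lambda^CN^{1/2}$.
\end{lem}

\begin{proof}
We work in the frame. After discarding the points where $|Eg|<\delta/2$, we may assume that $|Eg|\ge\delta/2$ on $\Omega$ and $\int_\Omega|Eg|\ge\delta/2$. The letter $Q$ runs over a tiling of $\R^d$ by unit cubes, with centers $x_Q$.

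\smallskip
\emph{Step 1: wave packets.} Fix $\psi\in C_c^\infty(\B)$ with $\psi\ge0$ and $\int\psi^2=1$, and put $\rho(x)=(1+|x|)^{-2d-2}$. Let $\theta\in V+\B$ and $|t|\le1$. By \eqref{phase}, on $\theta+\B$ the gradient of $\phi_z$ is comparable in length to $x-tv$, and the higher derivatives are $O(1+|x-t\theta|)$. Integration by parts gives
\begin{equation}\label{packet}
\Big|\int e^{i\phi_z(v)}a(v-\theta)\,dv\Big|\lesssim\rho(x-t\theta)
\end{equation}
for amplitudes $a$ supported in $\B$ with bounded derivatives. Put $m_\theta(\xi)=\psi(v(\xi)-\theta)$ and
\[
W(t)=\int_{V+\B}m_\theta(D)^2e^{it\Phi(D)}\,d\theta,\qquad F^\theta=m_\theta(D)F .
\]
The symbol of $W(0)$ takes values in $[0,1]$ and equals $1$ on $V^*$. So, as in \eqref{TT},
\begin{equation}\label{TT2}
\Big|\int Eg\,\overline G\,\Big|^2\lesssim\iint\langle W(t-s)G_s,G_t\rangle\,ds\,dt .
\end{equation}
By \eqref{packet} and Plancherel's theorem,
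\begin{equation}\label{W1}
\|W(t)\|_{L^1\to L^\infty}\lesssim|t|^{-d},\qquad|F^\theta|\lesssim\rho*|F|,\qquad\int\|F^\theta\|_2^2\,d\theta\le\|F\|_2^2 .
\end{equation}

By \eqref{bilip}, each unit ball of frequencies meets the support of $m_\theta$ only for $\theta$ in a set of bounded measure. Multiply $W(t)F$ by a Schwartz function that has compact spectrum and modulus at least $1$ on $Q$. Plancherel's theorem and \eqref{packet} then give
\begin{equation}\label{W2}
\int_Q|W(t)F|^2\lesssim\iint\rho(x_Q-y-t\theta)\,|F^\theta(y)|^2\,dy\,d\theta\lesssim|t|^{-d}\,\big\|\rho*|F|\big\|_2^2 .
\end{equation}

\smallskip
\emph{Step 2: a single density.} For $j\ge0$, let the slice $\Omega^j_t$ be the union of those sets $\Omega_t\cap Q$ whose measure lies in $(2^{-j-1},2^{-j}]$. Let $G=1_\Omega\operatorname{sgn}Eg$ and $G^j=G1_{\Omega^j}$. Then $\|\rho*|G^j_s|\|_2^2\lessapprox2^{-j}$, and $\Omega^l_t$ meets at most $2^{l+1}|\Omega^l_t|$ cubes. Apply the Cauchy--Schwarz inequality and \eqref{W2} on each cube. For $|t-s|\ge\sigma$ this gives
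\[
|\langle W(t-s)G^j_s,G^l_t\rangle|\lessapprox\sigma^{-d/2}\,2^{(l-j)/2}\,|\Omega^l_t| .
\]
Use this estimate when $j>l+J$, its adjoint when $l>j+J$, and the first bound in \eqref{W1} otherwise. For $J\ge1$, \eqref{TT2} becomes
\[
1\lessapprox\sigma+\sigma^{-d/2}2^{-J/2}+\sigma^{-d}J\max_j|\Omega^j| .
\]
Choosing $\sigma$ and then $J$, we find $j$ with $|\Omega^j|\gtrapprox1$. Replace $\Omega$ by $\Omega^j$, and put
\[
M=2^j,\qquad h_t=M\,\rho*1_{\Omega_t}.
\]
Then
\begin{equation}\label{dens}
|\Omega_t\cap Q|\le\frac1M,\qquad\sum_{Q\cap\Omega_t\ne\emptyset}\rho(x_Q-\cdot)\lesssim h_t\lesssim1,\qquad\int h_t\lessapprox M .
\end{equation}

\smallskip
\emph{Step 3: the plate.} Apply \eqref{TT2} to the new $\Omega$. We find a time $s$ and a function $F$ with $|F|\le1_{\Omega_s}$ and $\int_\Omega|W(t-s)F|^2\gtrapprox1$. The measure $d\mu=|F^\theta(y)|^2dy\,d\theta$ has mass $\lessapprox1$. By \eqref{W2} and \eqref{dens},
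\[
\int\Big(\int_0^1h_t(y+(t-s)\theta)\,dt\Big)d\mu\gtrapprox1 .
\]
By the Cauchy--Schwarz inequality the same holds with the inner integral squared. Write the square as an integral over times $t$ and $\tau$. As $h$ is bounded, we may discard the pairs for which two of $s,t,\tau$ are closer than a suitable $\epsilon\gtrapprox1$. By \eqref{W1}, the density of $\mu$ is $\lesssim M^{-2}h_s(y)^2\lesssim M^{-2}h_s(y)$. So, for some $t$, the hypotheses of Lemma \ref{lines} hold with a parameter $\epsilon\gtrapprox1$.

We obtain a plate $\PP$, with velocity $v_0$ and cross section $\Pi$, such that $|\Pi|\lessapprox M$ and $\int_\PP h\gtrapprox M$. The integral of $\rho$ over a slab of width $w$ is $O(w)$, so every width of $\Pi$ is $\gtrapprox1$. Moreover, $M^{-1}\int_\PP h$ is a weighted average of the measures of the intersections of $\Omega$ with translates of $\PP$. After translating and dilating $\PP$ we therefore have
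\begin{equation}\label{plate}
|\Omega\cap\PP|\gtrapprox1,\qquad\B\subset\Pi,\qquad|\Pi|\lessapprox M .
\end{equation}

\smallskip
\emph{Step 4: the frequencies of the plate.} By Lemma \ref{slab}(a) there is a number $A$ such that $V_0=V\cap(v_0+A\Pi)$ and $g_0=g1_{V_0^*}$ satisfy $\int_{\Omega\cap\PP}|Eg_0|^2\gtrapprox1$. Fix $v_1\in V_0$ and put
\[
V_1=V_0+2\B,\qquad H=V_1-V_1,\qquad\|z\|_*=\osc_{V_1}\phi_z .
\]
Then $\B\subset H\subset A\Pi$, so $|V_1|\lessapprox M$. Consider the kernel
\[
k_0(z)=\int e^{i\phi_z(v)}\,(\psi^2*1_{V_0+\B})(v)\,dv ,
\]
whose amplitude equals $1$ on $V_0$. For $|t|\le1/N$, \eqref{packet} gives $|k_0(z)|\lesssim|V_1|\,\rho(x-tv_1)$. The amplitude is also an average of characteristic functions of convex subsets of $V_1$ of measure at least $2^{-d}|V_1|$. So Lemma \ref{analytic}(iv),(v) gives $|k_0(z)|\lesssim|V_1|(1+\|z\|_*)^{-c}$. Taking the geometric mean,
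\[
|k_0(z)|\lesssim|V_1|\,(1+\|z\|_*)^{-c/2}\rho(x-tv_1)^{1/2}\qquad(|t|\le1/N).
\]

Cover $[0,1]$ by at most $2N$ intervals of length $1/N$. Over each interval, duality bounds $\int_\Omega|Eg_0|^2$ by a constant times the norm of convolution with $k_0$ on $L^2$ of that part of $\Omega$. We estimate this norm by Schur's test and the first bound in \eqref{dens}. Summing over the intervals, we get first $|V_1|\gtrapprox M$, and then, for every $\lambda\ge1$,
\[
1\lessapprox N|V_1|\,|Z_\lambda|+\lambda^{-c/2},\qquad Z_\lambda=\{z:|t|\le1/N,\ \|z\|_*\le\lambda\}.
\]
Thus $|Z_\lambda|\gtrapprox(N|V_1|)^{-1}$ for some $\lambda\lessapprox1$.

Let $\Gamma=\{x:\|(0,x)\|_*\le1\}$. For $v\in V_1$, let $\Gamma_v$ be the polar of $\Psi''(v)H$, so that $|\Gamma_v|$ is comparable to $1/|V_1|$. By \eqref{phase} and Lemma \ref{analytic}(iii),
\begin{equation}\label{markov}
x-tv\in C\|z\|_*\,\Gamma_v\qquad(z=(t,x),\ v\in V_1).
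\end{equation}
In particular $\Gamma\subset C\Gamma_v$. Each slice of $Z_\lambda$ lies in a translate of $2\lambda\Gamma$. The lower bound for $|Z_\lambda|$ therefore forces both $|\Gamma|\gtrapprox1/|V_1|$ and the existence of a point $(t,x)\in Z_\lambda$ with $|t|\gtrapprox1/N$.

If $X\subset Y$ are symmetric convex bodies, then $Y\subset C(|Y|/|X|)X$. Hence $\Gamma_v\subset A\Gamma$. Applying \eqref{markov} at the point just found and subtracting two values of $v$, we get $tH\subset A\Gamma$. Also $\Gamma_v\subset C\B\subset CH$. Finally, $H\subset A\Pi$ and $|H|\gtrapprox M\gtrapprox|\Pi|$. In summary,
\begin{equation}\label{summary}
\Gamma\subset CH,\qquad H\subset AN\Gamma,\qquad1\lessapprox|H|\,|\Gamma|\lesssim1,\qquad\Pi\subset AH ,
\end{equation}
and the bilinear form $\Psi''(v)$ is $O(1)$ on $H\times\Gamma$ for every $v\in V_1$.

\smallskip
\emph{Step 5: the new frame.} Choose a basis $e_i$ of determinant $\pm1$ in which the John ellipsoids of $H$ and $\Gamma$ are both diagonal, with semiaxes $a_i$ and $b_i$. Put $c_i=(a_ib_i)^{1/2}$; these are the semiaxes of the interpolation ellipsoid at parameter $1/2$. Since $\Psi''$ is symmetric,
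\[
|\Psi''(v)(e_i,e_l)|\lesssim\min\Big(\frac1{a_ib_l},\frac1{b_ia_l}\Big)\le\frac1{c_ic_l}\qquad(v\in V_1).
\]
By \eqref{summary}, $c_i\lesssim a_i\lessapprox N^{1/2}c_i$ and $1\lessapprox\prod c_i\lesssim1$. Let $L$ be the matrix with columns $c_ie_i$, multiplied by a scalar so that $|\det L|=1$. Then
\[
L\B\subset AH,\qquad H\subset AN^{1/2}L\B .
\]
Repeated use of Lemma \ref{analytic}(iii) shows that the derivatives of $\Psi\circ L$ of orders $2,\dots,D$ are $\lessapprox1$ on $L^{-1}V_1$.

Return to the coordinates of Section 3. There $V_1\subset3R\B$, so $\|L\|\lessapprox R$. By \eqref{summary}, $V_\Lambda(\PP)\subset v_1+A\Lambda H$. Apply Lemma \ref{analytic}(iv) on the convex hull of $V_1\cup V_\Lambda(\PP)$. It extends the derivative bounds to $V_\Lambda(\PP)$, with a loss of $(A\Lambda)^C$. Lemma \ref{frame} now gives a frame for $V_\Lambda(\PP)$ of size at most $(A\Lambda)^CN^{1/2}$.
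\end{proof}

\section{Sets of critical size}

\begin{prop}\label{key}
There are constants $\kappa,c_0>0$ with the following property. If $|\Omega|\le1$ and $\mathcal N(\Omega)>\delta$, then $\Omega$ has a subset $\Omega'$ with $|\Omega'|\gtrapprox1$ such that, for every $\epsilon\in(0,1)$,
\[
\int_{\Omega'}|Eg|\le\epsilon\|g\|_2\quad\text{whenever $g$ vanishes on }S_\epsilon ,
\]
where $S_\epsilon$ is a disjoint union of $\lessapprox\epsilon^{-C}$ Knapp caps, each of measure $c_0$.
\end{prop}

\begin{proof}
\emph{Step 1: preparation.} Choose $f$ with $\|f\|_2=1$ and $\int_\Omega|Ef|\ge\delta$, and discard the points where $|Ef|<\delta/2$. Let $\mu$ be the supremum of the measures of the parts of $\Omega$ lying over unit time intervals. By \eqref{TT}, for $\sigma<1<T$,
\[
\delta^2\lesssim\sigma+\sigma^{-d/2}T\mu+T^{-d/2}.
\]
So $\mu\gtrapprox1$. After a translation in time we may assume that $\Omega\subset[0,1]\times\R^d$ and $|\Omega|\gtrapprox1$.

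The slices with $|\Omega_t|>T$ contribute $O(T^{-1/2})$ to $\int_\Omega|Ef|$, so their union has measure $O(T^{-1/2}/\delta)$. Discarding them for a suitable $T$, we may also assume that $|\Omega_t|\lessapprox1$ for all $t$.

\smallskip
\emph{Step 2: expansion.} We claim that, after shrinking $\Omega$ once more, there is a number $\eta_0$ with $1\lessapprox\eta_0\le|\Omega|$ such that for every plate $\PP$ and every $\eta>0$
\begin{equation}\label{expand}
|\Omega\cap\PP|\ge\eta\quad\Longrightarrow\quad|\Omega\cap\Lambda\PP|\ge\eta_0\ \text{ for some }\Lambda\lessapprox\eta^{-2}.
\end{equation}
The point is that $\eta_0$ does not depend on $\eta$.

Put $k^\sigma=k1_{|t|\ge\sigma}$. By \eqref{TT} we can fix $\sigma,\lambda\gtrapprox1$ such that the functional
\[
\mathcal J(G)=\langle k^\sigma*G,G\rangle-\lambda\|G\|_1
\]
is at least $\lambda$ at $G=1_\Omega\operatorname{sgn}Ef$. The kernel $k^\sigma$ is bounded, so it defines a self-adjoint Hilbert--Schmidt operator on $L^2(\Omega)$. Hence $\mathcal J$ is weakly upper semicontinuous, and it attains its maximum over $\{|G|\le1_\Omega\}$ at some $G$.

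Replace $\Omega$ by $\{G\ne0\}$. Since $\mathcal J(G)\ge\lambda$ and $|k^\sigma|\lesssim\sigma^{-d/2}$, we still have $|\Omega|\gtrapprox1$. For any $X\subset\Omega$, compare $G$ with $G-sG1_X$ and let $s\downarrow0$. This shows that $|k^\sigma*G|\ge\lambda/2$ almost everywhere on $\Omega$.

Now let $X\subset\Omega\cap\PP$ have measure $\eta$, and put $G'=1_X\operatorname{sgn}(k^\sigma*G)$. Then
\[
\frac{\lambda\eta}2\le\langle k^\sigma*G,G'\rangle\le\int_\Omega|k^\sigma*G'|\lesssim\sigma^{-d/2}\eta\,|\Omega\cap\Lambda\PP|+\Lambda^{-1/2}.
\]
Outside $\Lambda\PP$ we have used Lemma \ref{slab}(b), applied at each time $t$ to the restriction of $G'$ to the times at distance at least $\sigma$ from $t$. Taking $\Lambda=C(\lambda\eta)^{-2}$ proves \eqref{expand}, with $\eta_0=c\lambda\sigma^{d/2}$.

\smallskip
\emph{Step 3: iteration.} Fix $\delta_0\gtrapprox1$ with $\delta_0\le\delta\eta_0/4$ and $|\Omega_t|\le1/\delta_0$ for all $t$. Call a convex set $V\subset R\B$ \emph{good} if $\int_\Omega|E(f1_{V^*})|\ge\delta_0$. The ball $R\B$ is good, and it has a frame of size $2R$.

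Let $V$ be good, with a frame of size $N$. Lemma \ref{step}, with $\delta_0$ in place of $\delta$, gives a plate $\PP$ with $|\Omega\cap\PP|\gtrapprox1$. By \eqref{expand} there is $\Lambda\lessapprox1$ with
\[
\int_{\Omega\cap\Lambda\PP}|Ef|\ge\frac{\delta\eta_0}2\ge2\delta_0 .
\]
By Lemma \ref{slab}(a), applied to $\Lambda\PP$, the set $V_{\Lambda'}(\PP)$ is good for some $\Lambda'\lessapprox1$. By Lemma \ref{step} it has a frame of size at most $A_0N^{1/2}$. Here $A_0\lessapprox1$ depends neither on $V$ nor on $N$. After finitely many repetitions we reach a good set with a frame of size at most $2A_0^2$.

\smallskip
\emph{Step 4: the caps.} Apply Lemma \ref{step} to this last set, and put $\Omega'=\Omega\cap\PP$. Given $\epsilon$, let $V=V_\Lambda(\PP)$ with $\Lambda=C\epsilon^{-2}$. By Lemma \ref{slab}(a), the required estimate holds for all $g$ that vanish on $V^*$.

The set $V$ has a frame of size $\lessapprox\epsilon^{-C}$, and we work in it. By \eqref{bilip}, $V^*$ has diameter $\lessapprox\epsilon^{-C}$, and $(V+2\B)^*$ contains a neighborhood of $V^*$ of fixed radius. On that neighborhood $\Phi''=-(\Psi'')^{-1}$ is $O(1)$. Tile frequency space by cubes of a small fixed measure $c_0$, and let $S_\epsilon$ be the union of those that meet $V^*$. These cubes are Knapp caps with a fixed constant $\kappa$, and this property is unaffected by leaving the frame.
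\end{proof}

\section{Interpolation and the proofs of the main results}

\subsection{A weak type estimate}
Suppose that $p=2$, or that $p$ lies strictly between $2$ and an exponent $p_1\ge1$ for which $E:L^{p_1}(\Sigma)\to L^{q(p_1)}$ is bounded. That bound is invariant under our rescaling. We claim that, in the rescaled variables,
\begin{equation}\label{weak}
\int_\Omega|Ef|\lesssim\|f\|_p^{1-\beta}\sup_{|P|=c_0}\|E(f1_P)\|_\infty^\beta\qquad(|\Omega|\le1)
\end{equation}
for some $\beta>0$, where $P$ runs over Knapp caps.

Let $\|f\|_p=1$. The left side is $O(1)$, so we may write it as $C\delta$ with $C\ge2$ fixed and $\delta<1/2$. Discard the points where $|Ef|<\delta$. The Riesz--Thorin theorem, applied to $1_\Omega E$ as an operator into $L^1$, gives $\mathcal N(\Omega)\gtrapprox1$. Take $\Omega'$ from Proposition \ref{key}; then $\int_{\Omega'}|Ef|\gtrapprox1$.

Apply the Riesz--Thorin theorem again, now to $g\mapsto1_{\Omega'}E(g-g1_{S_\epsilon})$. It shows that the part of $f$ outside $S_\epsilon$ contributes $O(\epsilon^c)$ to this integral. For a suitable $\epsilon\gtrapprox1$, one of the $\lessapprox1$ caps of $S_\epsilon$ must therefore satisfy $\|E(f1_P)\|_\infty\gtrapprox1$. This proves \eqref{weak}. The estimate remains true if $\beta$ is decreased.

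We now undo the rescaling. For a set with $|\Omega|\ge1$, choose $R$ so that $|\Omega|=R^{d+2}$. The extension of $f(\cdot/R)$ from the rescaled surface is $R^dEf(R^2t,Rx)$, and $R^{2+d/p}=|\Omega|^{1/q'}$ for $q=q(p)$. So \eqref{weak} becomes
\begin{equation}\label{weak2}
\int_\Omega|Ef|\lesssim|\Omega|^{1/q'}\,\|f\|_p^{1-\beta}\,[f]_p^\beta .
\end{equation}
This also holds when $|\Omega|<1$. Indeed, the support of $f$ is covered by $O(1)$ disjoint Knapp caps of fixed size, so $\|Ef\|_\infty\lesssim\min(\|f\|_p,[f]_p)$.

\subsection{The proof of Theorem \ref{beyond}}
Use \eqref{weak} with $p=2$, and with $\beta$ so small that $p_*=2/(1-\beta)<2+2/d$. If $|f|\le1_X$, then $\|E(f1_P)\|_\infty\le c_0$. So in the rescaled variables, for $|\Omega|\le1$,
\[
\int_\Omega|Ef|\lesssim|X|^{1/p_*}.
\]
Undoing the rescaling gives $\int_\Omega|Ef|\lesssim|X|^{1/p_*}|\Omega|^{1/q(p_*)'}$ when $|\Omega|\ge1$. When $|\Omega|<1$ this follows from $\|Ef\|_\infty\le|X|$, since $|X|\lesssim1$.

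Thus $E$ is of restricted weak type $(p_*,q(p_*))$. It also maps $L^1$ to $L^\infty$. By real interpolation \cite[Chapter 5]{BL}, it maps $L^p$ into the Lorentz space $L^{q(p),p}\subset L^{q(p)}$ for $1<p<p_*$. \qed

\subsection{The proofs of Theorems \ref{main} and \ref{persist}}
In view of Theorem \ref{beyond}, it suffices to prove Theorem \ref{persist}. Let $q=q(p)$. Estimate \eqref{weak2} applies, with $1$ as the auxiliary exponent if $p<2$, and it bounds $\|Ef\|_{q,\infty}$. Real interpolation between $1$ and $p_1$ gives $\|Ef\|_{q,p}\lesssim\|f\|_p$. Since $p<q$, the upper bound follows from
\[
\|Ef\|_q\lesssim\|Ef\|_{q,p}^{p/q}\,\|Ef\|_{q,\infty}^{1-p/q}.
\]

For the lower bound, let $P$ be a Knapp cap. The spectrum of $E(f1_P)$ lies in a parallelepiped of $\R^{1+d}$ of measure $2\kappa|P|^{1+2/d}$. By Bernstein's inequality,
\[
\|E(f1_P)\|_\infty\lesssim|P|^{1/p'}\|E(f1_P)\|_q\lesssim|P|^{1/p'}\|Ef\|_q .
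\]
The last step holds because characteristic functions of parallelepipeds are uniformly bounded multipliers on $L^q$. \qed

\subsection{The proof of Corollary \ref{alt}}
Theorem \ref{main} provides Knapp caps $P_k$ such that, after modulating $f_k$, we have $|\int_{P_k}f_k|\ge c|P_k|^{1/2}$. If $|P_k|\to0$, the second alternative holds.

Otherwise, along a subsequence, $1_{P_k}$ converges in $L^2$ to a nonzero limit, and $f_k\rightharpoonup f\ne0$. Then $Ef_k\to Ef$ pointwise. With $q=2+4/d$, the Brezis--Lieb lemma \cite{BrL} gives in the usual way
\[
1\le\|f\|_2^q+(1-\|f\|_2^2)^{q/2}.
\]
Hence $\|f\|_2=1$, and $f_k\to f$ in norm. \qed

\appendix

\section{Analytic functions on convex sets}

Estimates of the following kind are known; see \cite{FN,Br}. We include a proof of the form that we use.

\begin{lem}\label{analytic}
Let $\mathcal X$ be a finite dimensional real vector space of functions that are holomorphic in the complex ball of radius $100d^2r$ about $0$ and real on $\R^d$. There are constants $D,C,c>0$ such that the following hold for all $g\in\mathcal X$ and all convex bodies $V\subset r\B$.
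\begin{enumerate}
\item[(i)] If $v\in r\B$ and $L$ is a real matrix with $\|L\|\le r$, then $G(w)=g(v+Lw)$ satisfies $|G|\le C\max_{|\alpha|\le D}|\partial^\alpha G(0)|$ on the polydisc $|w_j|\le8d$.
\item[(ii)] On any segment in $r\B$, either $g$ vanishes identically or it has at most $C$ zeros.
\item[(iii)] $|h\cdot\nabla g(v)|\le C\sup_V|g|$ for $v\in V$ and $h\in V-V$.
\item[(iv)] If $g\ne0$, then $|\{v\in V:|g(v)|\le\epsilon\sup_V|g|\}|\le C\epsilon^c|V|$. In particular, $\sup_V|g|\le C(|V|/|X|)^{C}\sup_X|g|$ for $X\subset V$ of positive measure.
\item[(v)] $|\int_Ve^{ig}|\le C|V|(1+\osc_Vg)^{-c}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $g$ range over the unit sphere of $\mathcal X$, so that $a=(g,v,L)$ ranges over a compact set. The Taylor coefficients $c_\alpha(a)$ of $G$ are holomorphic in $a$ near this set, and are $O((16d)^{-|\alpha|})$ there. At any point $a_0$, the ideal generated by their germs is generated by finitely many of them, say by those with $|\alpha|\le D$.

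By Cartan's theorem \cite[Section 6.3]{Hor}, there are arbitrarily small polydiscs about $a_0$ with the following property. Every bounded holomorphic function $u$ on the polydisc whose germ lies in the ideal is a combination of the generators, with holomorphic coefficients bounded by $C\sup|u|$. On such a polydisc,
\[
|c_\alpha(a)|\le C(16d)^{-|\alpha|}\max_{|\gamma|\le D}|c_\gamma(a)| .
\]
Sum the Taylor series, and cover the parameter set by finitely many polydiscs.

By (i), all nonzero functions $G$, once normalized, lie in a compact family $\mathcal F$ of holomorphic functions on $|w_j|<8d$ that does not contain $0$. Taking $L$ with only one nonzero column and using Hurwitz's theorem, we get (ii).

For (iii) and (iv), use John's theorem to choose $v$ and $L$ with $v+L\B\subset V\subset v+dL\B$. By compactness, the following bounds hold uniformly on $\mathcal F$: we have $\sup_\B|G|\ge c$, each derivative of $G$ is bounded on $2d\B$, and $\sum_{|\alpha|\le m}|\partial^\alpha G|\ge c$ on $d\B$ for some $m$. The first two bounds give (iii). By the last two, $d\B$ is covered by $O(1)$ balls, on each of which some directional derivative of order at most $m$ is bounded below. The one-dimensional sublevel set estimate then gives (iv).

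(v) We may assume that $\omega=\osc_Vg\ge1$. There is $h\in V-V$ with $\sup_V|h\cdot\nabla g|\ge\omega$. Apply (ii) and (iv) to the space spanned by the first and second derivatives of elements of $\mathcal X$. The subset of $V$ where $|h\cdot\nabla g|\le\omega^{1/2}$ has measure $O(\omega^{-c/2}|V|)$.

The rest of $V$ meets each line parallel to $h$ in $O(1)$ intervals on which $h\cdot\nabla g$ is monotone. By van der Corput's lemma, each line contributes $O(|h|\omega^{-1/2})$. Finally, by convexity, the projection of $V$ along $h$ has measure at most $d|V|/|h|$.
\end{proof}

\section{Sets that contain many lines}

\begin{lem}\label{lines}
Let $0<\epsilon<1/2$ and $M>0$. Let $h$ be a function on $[0,1]\times\R^d$ with $0\le h\le1/\epsilon$ and $\int h_\tau\le M/\epsilon$ for all $\tau$. Let $s,t\in[0,1]$ with $|s-t|\ge\epsilon$, and let $J$ be the set of $\tau\in[0,1]$ at distance at least $\epsilon$ from both. Suppose that
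\[
\int_J\iint h_s(y)\,h_t(y+(t-s)\theta)\,h_\tau(y+(\tau-s)\theta)\,dy\,d\theta\,d\tau\ge\epsilon M^2 .
\]
Then there is a plate $\PP$, whose cross section has measure at most $C\epsilon^{-C}M$, such that $\int_\PP h\ge c\epsilon^CM$.
\end{lem}

\begin{proof}
By dilation we may assume that $M=1$. In this proof $\lessapprox$ refers to $\epsilon$. Write the integral as $\int h_s(y)w(y)\,dy$, and let $a$ be the restriction of $h_s$ to $\{w\ge\epsilon^2/2\}$. Then $\int aw\ge\epsilon/2$.

We first find the cross section. Put $x=y+(t-s)\theta$ and $\lambda=(\tau-s)/(t-s)$. Let $b_\tau$ be the density of the image of $a(y)h_t(x)\,dy\,dx$ under $(y,x)\mapsto(1-\lambda)y+\lambda x$. Then $\int_J\int h_\tau b_\tau\gtrapprox1$, so $\int_J\|b_\tau\|_2^2\,d\tau\gtrapprox1$. If $r_0$ and $r_1$ are the autocorrelation functions of $a$ and $h_t$, then
\[
\|b_\tau\|_2^2=|\lambda|^{-d}\int r_0(u)\,r_1(\omega u)\,du,\qquad\omega=\frac{\tau-t}{\tau-s}.
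\]
On $J$ we have $|\omega|\le1/\epsilon$ and $|d\omega/d\tau|\ge\epsilon$. Majorize $1_{|\omega|\le1/\epsilon}$ by a nonnegative function with integral $O(1/\epsilon)$ and spectrum in $[-1,1]$. Expressing $r_1$ through its Fourier transform, we get
\[
(\nu\times\mu)\{(u,\zeta):|u\cdot\zeta|\le1\}\gtrapprox1,\qquad d\nu=r_0(u)\,du,\quad d\mu=|\widehat{h_t}(\zeta)|^2d\zeta .
\]
Both measures have mass $\lessapprox1$, and $\mu$ has density $\lessapprox1$.

By H\"older's inequality, the tuples $(u_0,\dots,u_d,\zeta)$ with $|u_i\cdot\zeta|\le1$ for all $i$ have $\nu^{d+1}\times\mu$ measure $\gtrapprox1$. By symmetry we may keep only those tuples for which $|\det(u_1,\dots,u_d)|$ is the largest among all choices of $d$ of the vectors. This determinant is nonzero almost everywhere. Cramer's rule then gives
\[
u_0\in\Pi:=\Big\{\sum_{i=1}^d\sigma_iu_i:|\sigma_i|\le1\Big\}.
\]
So for some $u_1,\dots,u_d$ we have $\nu(\Pi)\,\mu(\Pi')\gtrapprox1$, where $\Pi'=\{\zeta:|u_i\cdot\zeta|\le1,\ 1\le i\le d\}$. Since $\mu(\Pi')\lessapprox|\Pi'|=4^d/|\Pi|$, it follows that $|\Pi|\lessapprox1$. Since $\nu(\Pi)\gtrapprox1$, there is $y_0$ with $\int_{y_0+\Pi}a\gtrapprox1$. By the definition of $a$, this gives $\int_{y_0+\Pi}w\gtrapprox1$.

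It remains to find the velocity. Tile $\R^d$ by translates $\theta_i+\Pi$, and let
\[
\PP_i=\{(\tau,x):0\le\tau\le1,\ x-y_0-(\tau-s)\theta_i\in2\Pi\}.
\]
A line with $y\in y_0+\Pi$ and $\theta\in\theta_i+\Pi$ stays in $\PP_i$. Parametrizing these lines by their positions at the times $t$ and $\tau$, we obtain
\[
1\lessapprox\int_{y_0+\Pi}w\le\epsilon^{-d}\sum_i\Big(\int_{(\PP_i)_t}h_t\Big)\Big(\int_{\PP_i}h\Big).
\]
Each point lies in $O(\epsilon^{-d})$ of the slices $(\PP_i)_t$, so the first factors have sum $\lessapprox1$. Hence $\int_{\PP_i}h\gtrapprox1$ for some $i$.
\end{proof}

\end{document}
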